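\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\g{\mathfrak g}
\newcommand\br{\mathbf r}
\newcommand\ep{\varepsilon}
\newcommand\tk{\widetilde\kappa}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Heterogeneous ubiquity in the space of lattices]{Heterogeneous ubiquity in the space of lattices and equidistribution at the optimal scale}
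\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a homogeneous self-similar measure on $\R^d$ of dimension $\kappa$, not carried by a hyperplane; multinomial measures are the main example. Place $\mu$ on an expanding horosphere of $\SL_{d+1}(\R)/\Gamma$ and dilate it by $e^T$. Counting balls shows that the resulting measure cannot be equidistributed at the scale $e^{-\sigma T}$ when
\[\sigma>\frac{\kappa}{d^2+2d-\kappa}.\]

We prove that it is equidistributed at this scale, with an exponentially small error, for every $\sigma$ below this threshold. The lattice $\Gamma$, the base point and $\kappa>0$ are arbitrary.

As an application, the congruence lattices whose generator has prescribed digit frequencies form an optimal ubiquitous system, and the Hausdorff dimension of the associated limsup-sets is computed. We also find the exact scale down to which the denominators of the Farey arcs meeting a Cantor set are equidistributed.
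\end{abstract}

\maketitle

\section{Introduction}

The theorem of Jarn\'ik and Besicovitch on well approximable numbers is the model of a method in two steps. Given points $x_n$ in a space of dimension $D$, one first shows that almost every point lies in infinitely many balls $B(x_n,\lambda_n)$, with radii as small as counting allows. A ubiquity theorem \cite{DMPV,BV} then gives the value $D/\delta$ for the Hausdorff dimension of $\limsup_n B(x_n,\lambda_n^\delta)$.

Barral and Seuret \cite{BS} adapted the second step to systems conditioned by a multifractal measure, typically by prescribing the frequencies of the digits of $x_n\in[0,1]^d$. The selected points gather near a fractal set, whose dimension replaces $D$. The arithmetic of a point of $\R^d$, however, is read on the lattices attached to it. In the space of lattices, one expects a condition on digits to reduce the number of points and to leave no other trace. The difficulty then lies in the first step, as the following example shows.

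\smallskip

Let $X$ be the space of unimodular lattices of $\R^{d+1}$. Its dimension is $D=d^2+2d$. Fix an integer $b\ge2$ and, for $\mathbf k\in\{0,\dots,b^n-1\}^d$, set
\[L_{n,\mathbf k}=b^{-nd/(d+1)}\big\{(\mathbf p,q)\in\Z^d\times\Z:\ \mathbf p\equiv q\mathbf k \bmod b^n\big\}\in X.\]
Let $\pi$ be a probability vector on $\{0,\dots,b-1\}^d$ whose support lies in no affine hyperplane, and let $\kappa=-\sum_i\pi_i\log_b\pi_i$. Denote by $\mathcal A_n$ the set of those $\mathbf k$ whose $n$ digits belong to the support of $\pi$ and have frequencies within $n^{-1/3}$ of $\pi$. Since $\#\mathcal A_n=b^{n(\kappa+o(1))}$, the natural radius is $\lambda_n=b^{-n\kappa/D}$. How large is the set
\[S_\pi(\delta)=\bigcap_{N\ge1}\ \bigcup_{n\ge N}\ \bigcup_{\mathbf k\in\mathcal A_n}B(L_{n,\mathbf k},\lambda_n^\delta)\ ?\]

Earlier work on questions of this type follows two lines.
\begin{itemize}
\item Without a condition on the digits, the $L_{n,\mathbf k}$ fill a large part of a Hecke orbit. Results at the optimal scale then come from spectral theory, through temperedness or density estimates \cite{GGN,JK,AJ}.
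\item With such a condition, the lattices are the positions of a random walk on $X$ \cite{SW}. Khalil and Luethi \cite{KL} proved effective equidistribution for measures of large dimension. B\'enard, He and Zhang \cite{BHZ1,BHZ2} proved it for all irreducible self-similar measures, and deduced Khintchine's theorem for them. Their exponent is small and unspecified. It shows that $S_\pi(\delta)$ has full measure for $\delta$ close enough to $0$.
\end{itemize}

In this paper the optimal scale is reached in the second setting. Here are two consequences of our main result, Theorem~\ref{main}.

\begin{theorem}\label{ubiq}
If $0<\delta<1$, almost every lattice belongs to $\bigcup_{\mathbf k\in\mathcal A_n}B(L_{n,\mathbf k},\lambda_n^\delta)$ for all large $n$. If $\delta\ge1$, then $\dim S_\pi(\delta)=D/\delta$.
\end{theorem}

The second one concerns the rationals which satisfy a Besicovitch condition, as in \cite{BS}. Take $d=1$ and $Q=b^{n/2}$. Let $x\in[0,1]$ have independent digits, the first $n$ with law $\pi$ and the others uniform. Let $p/q<x<p'/q'$ be its neighbors in the Farey sequence of order $Q$. Finally, let $\omega$ be the probability measure with density $1/(\zeta(2)uv)$ on the triangle $\{u,v\le1<u+v\}$.

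\begin{theorem}\label{farey}
Cut the plane into a grid of squares $C$ of side $Q^{-\sigma}$. Then
\[\lim_{n\to\infty}\ \sum_C\Big|\PP\big((q/Q,q'/Q)\in C\big)-\omega(C)\Big|=\begin{cases}0&\text{if }0<\sigma<\kappa,\\2&\text{if }\sigma>\kappa.\end{cases}\]
\end{theorem}

For the middle third Cantor set, there are only about $Q^{2\kappa}$ such pairs $(q,q')$, with $\kappa=\log2/\log3$. They nevertheless visit almost all the squares of side $Q^{1-\kappa+\ep}$ in the dilated triangle.

\smallskip

The proof rests on a sharp entropy inequality for the adjoint action (Theorem~\ref{linear}). Its closest relatives are the Marstrand theorems for uniformly perfect measures of directions of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. Our inequality concerns boxes with three side lengths and a family of flags subject to algebraic constraints, and we prove it directly. Submodularity of information forces the measure to be locally a product in many frames at once, and such a measure is invariant in some directions.

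Several ideas come from elsewhere. The last principle is that of the high entropy method of Einsiedler and Katok \cite{EK}. Averaging over scales follows Hochman and Shmerkin \cite{HS}, and Gaussian smoothing is used for self-similar measures by Kittle and Kogler \cite{KK}. From Shmerkin and Solomyak \cite{SS} we borrow the idea of setting aside one digit in every $M$, and that of passing from entropy to $L^q$ sums with $q$ near $1$.

\smallskip

Section~\ref{secdef} contains the definitions and the statements. Theorems~\ref{upper}, \ref{linear} and~\ref{main} are proved in Sections~\ref{secupper}, \ref{seclinear} and~\ref{secmain}. Section~\ref{secex} returns to the two examples above.

\section{Definitions and statement of results}\label{secdef}

\subsection{The homogeneous space}

Let $G=\SL_{d+1}(\R)$, let $\Gamma$ be any lattice in $G$, and let $m$ be the Haar probability measure on $X=G/\Gamma$. The Hilbert--Schmidt norm on the Lie algebra $\g$ defines a right-invariant metric on $G$, hence a metric on $X$. The action of $g\in G$ on $X$ is $\|\Ad g\|$-Lipschitz. We write $\inj(z)$ for the injectivity radius at $z$, and $D=\dim G=d^2+2d$. Set
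\[a_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix},\]
so that $a_tu(x)a_{-t}=u(e^tx)$.

Write $\g=\g_+\oplus\g_0\oplus\g_-$, where $\Ad a_t$ acts by $e^t$, $1$ and $e^{-t}$. We identify $\g_+$ with $\R^d$, so that $u(x)=\exp x$. For $x\in\g_+$ and a row vector $w\in\g_-$, one has $[x,w]=\operatorname{diag}(xw,-wx)$ and $[x,[x,w]]=-2(wx)x$. Hence every subspace $U\subset\g_-$ of dimension $k\ge1$ satisfies
\begin{equation}\label{bracket}
\dim[\g_+,U]=dk\qquad\text{and}\qquad[\g_+,[\g_+,U]]=\g_+.
\end{equation}

For $s\ge0$ and $f:X\to\R$, let $\|f\|_{(s)}=\max(\|f\|_\infty,e^{-s}\Lip f)$. For a probability measure $\nu$ on $X$, put
\[W_s(\nu)=\sup\big\{|\nu(f)-m(f)|:\ \|f\|_{(s)}\le1\big\}.\]
By Kantorovich duality, there is a coupling $(Z,Z')$ of $\nu$ and $m$ such that
\begin{equation}\label{coupling}
\E\min\big(1,e^s\dist(Z,Z')\big)\le W_s(\nu).
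\end{equation}
So a small value of $W_s(\nu)$ means that $\nu$ is equidistributed at the scale $e^{-s}$.

\subsection{Homogeneous self-similar measures}

\begin{definition}
A \emph{homogeneous self-similar measure} with step $\ell>0$ is the law of $\sum_{k\ge1}e^{-k\ell}\xi_k$, where the digits $\xi_k$ are i.i.d.\ and take finitely many values in $\R^d$. It is \emph{irreducible} if these values lie in no affine hyperplane. It is \emph{multinomial} if $e^\ell$ is an integer $b$ and $\xi_k\in\{0,\dots,b-1\}^d$.
\end{definition}

No separation is assumed, and the Dirac mass $\delta_0$ is allowed. By \cite{FH}, such a measure $\mu$ is exact dimensional: $\log\mu(B(x,r))/\log r$ tends to a constant $\dim\mu$ for $\mu$-almost every $x$.

Throughout, $\mu$ is an irreducible homogeneous self-similar measure, with step $\ell$, digits $\xi_k$ and dimension $\kappa$. We set $x_n=\sum_{k\le n}e^{-k\ell}\xi_k$. We also fix an independent random vector $y$ whose law $\mu'$ is any homogeneous self-similar measure, with step $\ell'$ and dimension $\kappa'$. Given $z_0\in X$, define
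\[\nu_n=\text{law of }\ a_T\,u(x_n+e^{-T}y)\,z_0\quad(T=n\ell),\qquad\sigma^*=\frac{\kappa}{D-\kappa'}.\]

\subsection{The critical scale}

The first statement is an elementary obstruction.

\begin{theorem}\label{upper}
Suppose that $\mu'=\mu$ or that $\mu$ is multinomial. If $\sigma>\sigma^*$, then $\liminf_nW_{\sigma T}(\nu_n)\ge1$.
\end{theorem}

The main result says that there is no other obstruction.

\begin{theorem}\label{main}
For every $\sigma\in[0,\sigma^*)$ there are $C,c>0$ such that
\[W_{\sigma T}(\nu_n)\le Ce^{-cT}\qquad\text{for all }n\ge1.\]
The constants are uniform for $z_0$ in a compact set.
\end{theorem}

\begin{remark}
{\em 1.} If $\mu'=\mu$, then $\nu_n$ is the image of $\mu$ under $x\mapsto a_Tu(x)z_0$, and $\sigma^*=\kappa/(D-\kappa)$. The result extends at once to all real $T$. For the Cantor measure, $\sigma^*=0.266\ldots$ If $\mu'=\delta_0$, then $\nu_n$ is the law of the random walk with steps $u(\xi_k)a_\ell$, and $\sigma^*=\kappa/D$.

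\smallskip
{\em 2.} From \cite{BHZ2} we only use the recurrence estimate (\ref{rec}). For our class of measures we thus obtain a new proof of their equidistribution theorem, without discretized projection theorems. Our constant $c$ is not effective, and we do not treat unequal ratios or rotations.

\smallskip
{\em 3.} Theorem~\ref{main} describes most balls of radius $e^{-\sigma T}$, not a prescribed one. It does not settle the conjecture of Bugeaud and Durand \cite{BD} on well approximable points of the Cantor set, proved near Dirichlet's exponent in \cite{HL}.
\end{remark}

\subsection{An entropy inequality in the Lie algebra}

Let $H$ denote Shannon entropy, and let $\lfloor v\rfloor$ be the vector of integer parts of the coordinates of $v$ in a fixed orthonormal basis.

\begin{theorem}\label{linear}
Let $\theta$ and $Y$ be random vectors in $\g_+$ with homogeneous self-similar laws. Assume that the law of $\theta$ is irreducible, and that the law of $Y$ has step $\widetilde\ell$ and dimension $\tk$. Put $\sigma=\tk/(D-\tk)$.

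For every $\ep>0$ there is $\tau_0$ with the following property. Let $V'$ be any bounded random vector in $\g$, with $\theta,Y,V'$ independent. Let $c\in[1,e^{\widetilde\ell}]$ and $V=V'+cY$. Then for every $\tau\ge\tau_0$,
\begin{equation}\label{growth}
H\Big(\big\lfloor e^{\sigma\tau}\Ad(a_\tau u(\theta))V\big\rfloor\ \Big|\ \theta\Big)\ge H(\lfloor V\rfloor)+(D\sigma-\ep)\tau.
\end{equation}
\end{theorem}

The dimension of the law of $\theta$ does not appear in (\ref{growth}), and it will be very small in our application. Note that
\begin{equation}\label{sigma}
(1+\sigma)\tk=D\sigma\qquad\text{and}\qquad0\le\sigma\le1/(d+1).
\end{equation}

\section{Concentration below the critical scale: Proof of Theorem~\ref{upper}}\label{secupper}

Fix a small $\ep>0$. The map $x\mapsto a_Tu(x)z_0$ is $e^T$-Lipschitz.

$\bullet$ Suppose that $\mu'=\mu$. By exact dimensionality, $e^{(\kappa+\ep)(1+\sigma)T}$ balls of radius $e^{-(1+\sigma)T}$ carry a $\mu$-mass tending to $1$.

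$\bullet$ Suppose that $\mu$ is multinomial. With probability tending to $1$, $x_n$ lies in a set of $e^{(\kappa+\ep)T}$ points, and $y$ lies in a union of $e^{(\kappa'+\ep)\sigma T}$ balls of radius $e^{-\sigma T}$.

In both cases, since $\kappa+\kappa'\sigma<D\sigma$, we obtain a union $E_n$ of $o(e^{D\sigma T})$ balls of radius $e^{-\sigma T}$ such that $\nu_n(E_n)\to1$. The function $f=\min(1,e^{\sigma T}\dist(\cdot,E_n))$ then satisfies $\nu_n(f)\to0$ and $m(f)\to1$.\qed

\section{Growth of entropy. Proof of Theorem~\ref{linear}}\label{seclinear}

We begin with a rigidity lemma. For a non-zero Radon measure $\omega$ on a Euclidean space, let $\Stab(\omega)$ be the closed group of translations which map $\omega$ to a multiple of itself. A measure on $\g$ is called a \emph{product} if it has the form $\omega_+\otimes\omega_0\otimes\omega_-$.

\begin{lemma}\label{rigid}
Let $\beta>0$, and let $(\delta_i)_{i\ge1}$ generate a dense subgroup of $\g_+$. Let $\omega$ be a non-zero product Radon measure on $\g$ whose images under the maps
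\begin{equation}\label{Ai}
A_iv=\Big(v_++[\delta_i,v_0]+\tfrac\beta2[\delta_i,[\delta_i,v_-]],\ \ v_0+\beta[\delta_i,v_-],\ \ v_-\Big)
\end{equation}
are all products. Let $U$ be the direction of the affine span of $\supp\omega_-$. If $U\ne0$, then $\Stab(\omega_0)\supset[\g_+,U]$ and $\Stab(\omega_+)=\g_+$.
\end{lemma}

\begin{proof}
We use the following observation twice. Suppose that $(x,w)\mapsto(T_wx,w)$ maps $\omega_1\otimes\omega_2$ to $\omega_1'\otimes\omega_2'$, where the $T_w$ are affine bijections depending continuously on $w$. Then $T_w\omega_1$ is proportional to $\omega_1'$ for every $w\in\supp\omega_2$. Indeed, $(T_w\omega_1)(F)\,\omega_2(dw)=\omega_1'(F)\,\omega_2'(dw)$ for every $F\in C_c$. Hence $(T_w\omega_1)(F)\,\omega_1'(F')=(T_w\omega_1)(F')\,\omega_1'(F)$ for almost every $w$, and by continuity on $\supp\omega_2$.

Fix $i$ and take $x=(v_+,v_0)$, $w=v_-$. For $w,w'\in\supp\omega_-$, the map $T_{w'}^{-1}T_w$ is a translation with $\g_0$-component $\beta[\delta_i,w-w']$. It preserves $\omega_+\otimes\omega_0$ up to a factor, so this component lies in $\Stab(\omega_0)$. Letting $i$ vary, we get $[\g_+,U]\subset\Stab(\omega_0)$.

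Moreover $T_w(\omega_+\otimes\omega_0)$ is a product of two factors. Hence so is the image of $\omega_+\otimes\omega_0$ under $(v_+,v_0)\mapsto(v_++[\delta_i,v_0],v_0)$. The observation gives $[\delta_i,v-v']\in\Stab(\omega_+)$ for $v,v'\in\supp\omega_0$. Since $\supp\omega_0$ is invariant under $[\g_+,U]$, (\ref{bracket}) concludes the proof.
\end{proof}

The letter $N$ denotes standard Gaussian vectors, independent of everything else. Let $v$ have law $\rho$ in a Euclidean space, with $M_2(\rho)=\E|v|^2<\infty$. For $R\ge0$ consider the mutual information
\[J(\rho;R)=I\big(v\,;\sqrt{e^{2R}-1}\,v+N\big).\]
If $\rho$ lives on $\g$, we define $J(\rho;R_+,R_0,R_-)$ in the same way, with one factor for each component. We need the following standard facts.

\smallskip
{\bf (a)} $J$ is concave in $\rho$, invariant under translations, and additive for product measures. One has $I(v;v+N)=H(\lfloor v\rfloor)+O(1)$, because $I(v;v+N\mid\lfloor v\rfloor)$ and $H(\lfloor v\rfloor\mid v+N)$ are bounded. So $J(\rho;R)=H(\lfloor e^Rv\rfloor)+O(1)$ for $R\ge1$.

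{\bf (b)} If $\rho$ is Gaussian with identity covariance in dimension $k$, then $J(\rho;R)=kR$. If $\rho$ is carried by an affine subspace of dimension $k$, then $J(\rho;R)\le kR+\frac k2\log(1+M_2(\rho))$.

{\bf (c)} $J$ is continuous along weakly convergent sequences on which $M_2$ is bounded. Indeed the densities $p$ of the output are bounded and converge pointwise, and the inequality $-p(z)\log p(z)\le|z|p(z)+e^{-|z|}$ controls the tails.

\begin{proof}[Proof of Theorem~\ref{linear}]
Suppose that (\ref{growth}) fails for some $\ep>0$ along a sequence of triples $(\tau,V',c)$ with $\tau\to\infty$. We omit the index of this sequence. Fix a large number $L$, and set $L'=(1-\sigma)L$.

\medskip
{\bf - First step:} An information function of three variables.

Let $W=\Ad(u(\theta))V$. For $\br=(r_+,r_0,r_-)\in\R^3$, put
\[W^\br=(e^{r_+}W_+,\,e^{r_0}W_0,\,e^{r_-}W_-),\qquad f(\br)=I(V;W^\br+N\mid\theta).\]
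Let $\rho_\br$ be the conditional law of $W^\br$ given $\theta$ and $W^\br+N$, translated by $-W^\br$. A sample of this conditional law differs from the observation $W^\br+N$ by a standard Gaussian vector, so
\begin{equation}\label{moment}
\E M_2(\rho_\br)\le4D.
\end{equation}

Two independent Gaussian observations with factors $e^r$ and $e^r\sqrt{e^{2R}-1}$ carry the same information as a single one with factor $e^{r+R}$. By the chain rule,
\begin{equation}\label{chain}
f(\br+\mathbf R)-f(\br)=\E J(\rho_\br;\mathbf R)\qquad(\mathbf R\in\R_+^3).
\end{equation}
For $*\in\{+,0,-\}$ let $\partial_*f(\br)=f(\br+e_*)-f(\br)$. These functions are non-negative, and uniformly bounded by {\bf (b)} and (\ref{moment}). Each of them is non-increasing in the two other coordinates. Indeed, up to a constant it is the conditional differential entropy of the additional observation, and further conditioning decreases this entropy.

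Let $F(t,s)=f(s+t,s,s-t)$. By {\bf (a)}, our assumption reads
\[F(\tau,\sigma\tau)-F(0,0)\le(D\sigma-\ep)\tau+O(1).\]
Choose $(t,s)$ uniformly in $\{0\le t\le\tau,\ 0\le s-\sigma t\le\sqrt\tau\}$, independently of the rest. Put
\[\br(t,s)=(s+t,\,s,\,s-t-L'),\qquad\rho=\rho_{\br(t,s)},\]
\[\Psi(\rho)=J\big(\rho;(1+\sigma)L,\sigma L,0\big)-J(\rho;0,0,L').\]
By (\ref{chain}), $\E(\Psi(\rho)\mid t,s)=F(t+L,s+\sigma L)-F(t,s)$. This telescopes along the lines of slope $\sigma$, and moving their endpoints to $(0,0)$ and $(\tau,\sigma\tau)$ changes $F$ by $O(L+\sqrt\tau)$. Therefore
\begin{equation}\label{psiup}
\E\Psi(\rho)\le(D\sigma-\ep)L+o(1).
\end{equation}

\medskip
{\bf - Second step:} The measure $\rho$ is almost a product.

Let $\Delta(\br)=\sum_*\partial_*f(\br)-\big(f(\br+(1,1,1))-f(\br)\big)$. If $v$ has law $\rho_\br$, consider the relative entropy of the law of $\sqrt{e^2-1}\,v+N$ with respect to the product of its three marginals. By (\ref{chain}), its expectation is $\Delta(\br)$. By monotonicity,
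\begin{align*}
\Delta(\br)&=\partial_+f(\br)-\partial_+f(\br+(0,1,0))+\partial_-f(\br)-\partial_-f(\br+(1,1,0))\\
&\le\partial_+f(\br)-\partial_+f(\br+(0,1,2))+\partial_-f(\br)-\partial_-f(\br+(2,1,0)).
\end{align*}
Now $\br(t,s)+(0,1,2)=\br(t-1,s+1)$ and $\br(t,s)+(2,1,0)=\br(t+1,s+1)$. These shifts change the law of $(t,s)$ by $O(\tau^{-1/2})$ in total variation. Hence
\begin{equation}\label{defect}
\E\,\Delta(\br(t,s))=O(\tau^{-1/2}).
\end{equation}

\medskip
{\bf - Third step:} The contribution of $Y$.

Let $\rho_+$ be the marginal of $\rho$ on $\g_+$. We claim that
\begin{equation}\label{tail}
\E\big(\tk R-J(\rho_+;R)\big)^+\le\eta(R)R,
\end{equation}
where $\eta(R)$ tends to $0$ as $R\to\infty$ and depends only on the law $\widetilde\mu$ of $Y$.

Let $j$ be the least integer with $j\widetilde\ell\ge s+t$. Write $Y=Y'+e^{-j\widetilde\ell}Y''$, where $Y'$ is the sum of the first $j$ terms. Condition on $t,s,\theta$, on the observation, and also on $V'$ and $Y'$. Then $W^\br$ equals a known vector plus $c'Y''$, with $e^{-\widetilde\ell}\le c'\le e^{\widetilde\ell}$. By Bayes' formula, the conditional law of $Y''$ has density at most $K=\exp(C(1+|N_+|))$ with respect to $\widetilde\mu$.

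By exact dimensionality, every probability measure with density at most $K$ has entropy at least $\tk R-o_K(R)$ at the scale $e^{-R}$. We now use {\bf (a)}, remove the conditioning on $V'$ and $Y'$ by concavity, and apply dominated convergence in $N_+$. This gives (\ref{tail}).

\medskip
{\bf - Fourth step:} Change of frame and passage to the limit.

Write $\theta=\sum_{j\ge1}\lambda^j\zeta_j$, and let $j(t)$ be the least $j\ge0$ with $\lambda^j\le e^{-t}$. For $i\ge1$, obtain $\theta^{(i)}$ by replacing $\zeta_{j(t)+i}$ with an independent copy. Then
\[\delta_i:=e^t(\theta^{(i)}-\theta)=\gamma\lambda^i\epsilon_i,\]
where $\gamma\in[\lambda,1]$ and the $\epsilon_i$ are i.i.d.\ differences of two independent digits. Define $\rho^{(i)}$ as we defined $\rho$, with the same $V,t,s$, but with $\theta^{(i)}$ and a new noise $N^{(i)}$. It has the same law as $\rho$.

Since $a_tu(\theta^{(i)})=u(\delta_i)a_tu(\theta)$, replacing $\theta$ by $\theta^{(i)}$ replaces $W^\br$ by $A_iW^\br$, where $A_i$ is given by (\ref{Ai}) with $\beta=e^{L'}$. Bayes' formula then shows that the finite measures
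\begin{equation}\label{bayes}
e^{-|A_iv-N^{(i)}|^2/2}\,\rho(dv)\quad\text{and}\quad e^{-|v-N|^2/2}\,(A_i^{-1}\rho^{(i)})(dv)\quad\text{are proportional.}
\end{equation}

By (\ref{moment}), the joint law of $\rho$, $M_2(\rho)$, $N$, $\gamma$ and $(\rho^{(i)},N^{(i)},\epsilon_i)_{i\ge1}$ is tight. We pass to a subsequence, apply Skorokhod's representation theorem, and keep the same letters for the limits. The bound (\ref{moment}) and the closed relation (\ref{bayes}) persist. By {\bf (b)} and (\ref{moment}) the variables $\Psi(\rho)$ are uniformly integrable. So {\bf (c)} shows that (\ref{tail}) persists and that
\begin{equation}\label{psilim}
\E\Psi(\rho)\le(D\sigma-\ep)L.
\end{equation}

By (\ref{defect}) and Pinsker's inequality, a Gaussian convolution of the limit $\rho$ is almost surely a product. Taking Fourier transforms, $\rho$ is a product. The same holds for each $\rho^{(i)}$. By (\ref{bayes}), the measure $\omega=e^{|v-N|^2/2}\rho(dv)$ and all its images $A_i\omega$ are products.

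Almost surely, every difference of two digits occurs infinitely often among the $\epsilon_i$. The closed group generated by the $\delta_i$ therefore contains the line spanned by each such difference. By irreducibility it is $\g_+$, and Lemma~\ref{rigid} applies.

\medskip
{\bf - Last step:} Lower bound for $\Psi(\rho)$.

Since $\rho$ is a product,
\[\Psi(\rho)=J(\rho_+;(1+\sigma)L)+J(\rho_0;\sigma L)-J(\rho_-;(1-\sigma)L).\]
Let $k$ be the dimension of the affine span of $\supp\rho_-$.

\smallskip\noindent
$\bullet$ If $k=0$, then $\Psi(\rho)\ge J(\rho_+;(1+\sigma)L)$.

\smallskip\noindent
$\bullet$ Suppose that $k\ge1$. A measure whose group $\Stab$ contains a subspace is the product of an exponential density on this subspace and of a measure on its orthogonal complement. By Lemma~\ref{rigid} and (\ref{bracket}), $\rho_+$ is therefore Gaussian with identity covariance, and $\rho_0$ has such a Gaussian factor of dimension $dk$. By {\bf (b)},
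\[\Psi(\rho)\ge\big(d(1+\sigma)+dk\sigma-k(1-\sigma)\big)L-\tfrac d2\log(1+M_2(\rho)).\]
By (\ref{sigma}), the coefficient of $L$ is non-increasing in $k$. For $k=d$ it equals $D\sigma$.

\smallskip
We combine the two cases with (\ref{sigma}), (\ref{moment}) and (\ref{tail}), and obtain
\[\E\Psi(\rho)\ge D\sigma L-2L\,\eta((1+\sigma)L)-\tfrac d2\log(1+4D).\]
This contradicts (\ref{psilim}) when $L$ is large enough.
\end{proof}

\section{From entropy to equidistribution. Proof of Theorem~\ref{main}}\label{secmain}

Implied constants may depend on $\Gamma,\mu,\mu'$ and on a compact set containing $z_0$. We use two known estimates, valid for some $\alpha_1,\alpha_2>0$. The first is the effective recurrence of the random walk, proved in \cite{BHZ2}:
\begin{equation}\label{rec}
\PP\big(\inj(a_{j\ell}u(x_j)z_0)<r\big)\ll r^{\alpha_1}\qquad(j\ge0,\ r>0).
\end{equation}
The second is the decay of matrix coefficients \cite{KM1,KM2}, which passes from smooth to bounded Lipschitz functions by mollification:
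\begin{equation}\label{mix}
\Big|\int f(gz)f(z)\,dm(z)-m(f)^2\Big|\ll\|f\|_{(0)}^2\,\|g\|^{-\alpha_2}\qquad(g\in G).
\end{equation}

The next lemma is also known (see \cite{BHZ2}); we include its short proof. Let $p_{\min}$ be the least probability of a digit. Fix a closed ball $B$ centered at $0$ and mapped into itself by all the maps $x\mapsto e^{-\ell}(\xi+x)$, and write $\|P\|=\sup_B|P|$.

\begin{lemma}\label{poly}
There is $\alpha_0>0$ such that $\PP(|P(x_j)|\le r\|P\|)\ll r^{\alpha_0}$ for every non-zero polynomial $P$ of degree at most $2$ and every $r\ge e^{-j\ell}$. Moreover $\kappa>0$.
\end{lemma}

\begin{proof}
The support of $\mu$ contains a translate of $e^{-\ell}A+e^{-2\ell}A$, where $A$ is the set of digits. Taking second and then first differences, we see that no such $P$ vanishes on it. By compactness there are $k\ge1$ and $c\in(0,1)$ with the following property. For every $P$, one has $|P|\ge c\|P\|$ on $\phi(B)$ for some $k$-fold composition $\phi$ of the above maps, and $\|P\circ\phi\|\ge c\|P\|$ for all of them. By induction, $\mu\{|P|<c^i\|P\|\}\le(1-p_{\min}^k)^i$. Affine $P$ give $\kappa>0$. Finally, $x_j$ differs from the full series by $O(e^{-j\ell})$.
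\end{proof}

For $j\ell\le T$, let $\nu_{j,T}$ be the law of $a_{j\ell}u(x_j+e^{-T}y)z_0$. We first show that this measure is nearly dominated by $m$ at all the scales allowed by counting.

\begin{proposition}\label{flat}
For every $\ep>0$ there is $c>0$ such that the following holds for $T$ large. If $T/4\le j\ell\le T$, $s\ge0$ and
\begin{equation}\label{admissible}
Ds\le\kappa j\ell+\kappa'(j\ell+s-T),
\end{equation}
then every Lipschitz function $F:X\to[0,1]$ satisfies
\[\nu_{j,T}(F)\le e^{\ep T}m(F)+2e^{-s}\Lip F+e^{-cT}.\]
\end{proposition}

\begin{proof}
We may assume that $\ep<1/8$, and it is enough to obtain the factor $e^{O(\ep)T}$.

\medskip
{\bf - First step:} $L^q$ sums.

For $s\ge0$, choose a maximal $e^{-s}$-separated subset of $X$, and let $\mathcal P_s$ be an associated Voronoi partition. For $K\ge1$ with $Ke^{-s}\ll1$, a ball of radius $Ke^{-s}$ meets $O(K^D)$ atoms. Given $q\in(1,2]$ and a finite measure $\rho$, set $\Sigma_s(\rho)=\sum_{P\in\mathcal P_s}\rho(P)^q$. We shall repeatedly use
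\begin{equation}\label{elem}
\sum_{i\le K}p_i^q\le\Big(\sum_{i\le K}p_i\Big)^q\le K^{q-1}\sum_{i\le K}p_i^q.
\end{equation}
In particular, if $s'\ge s$ and $\|\Ad g^{-1}\|\le K\ll e^s$, then
\begin{equation}\label{move}
\Sigma_{s'}(g\rho)\le(CK^D)^{q-1}\Sigma_s(\rho).
\end{equation}

\medskip
{\bf - Second step:} The critical scale at intermediate times.

Let $x=x_j+e^{-T}y$ and $Z_t=a_tu(x)z_0$. The vector $x$ is a sum of independent terms. We give the \emph{depth} $k\ell$ to the $k$-th term of $x_j$, and the depth $T+k\ell'$ to the $k$-th term of $e^{-T}y$. Put
\[h(a)=\kappa\min(a,j\ell)+\kappa'(a-T)^+,\]
and let $s_t$ be the unique solution of $Ds_t=h(t+s_t)$. The function $t\mapsto s_t$ has at most three affine pieces. Their slopes are $\tk/(D-\tk)$, where $\tk$ is successively the dimension of $\mu$, $\delta_0$ and $\mu'$. For $t\le j\ell$ one has $\kappa t/D\le s_t\le t/2$. Condition (\ref{admissible}) implies $s\le s_{j\ell}$.

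We choose parameters in the following order. The integer $M$ satisfies $\log(1/p_{\min})\le\ep M\ell$. The number $\tau$ is a large multiple of $M\ell$, so that Theorem~\ref{linear} holds when $\theta$ has the law of $\sum_{i\ge1}e^{-iM\ell}\xi_i$ and $Y$ has the law $\mu$, $\delta_0$ or $\mu'$. Then $q$ is close to $1$, and finally $T$ is large. Unless indicated, implied constants are independent of $M$, $\tau$ and $q$.

Let $\mathcal T$ be the set of multiples of $\tau$ in $[\ep T,j\ell]$. For $t\in\mathcal T$, let $\mathcal G_t$ be the event
\[\inj\big(a_{t'}u(x_{t'/\ell})z_0\big)\ge e^{-s_{t'}/2}\quad\text{for all }t'\in\mathcal T,\ t'\le t.\]
It depends only on the terms of depth at most $t$. By (\ref{rec}), its complement has probability $O(Te^{-\alpha_1\kappa\ep T/(2D)})$. Let $\rho_t=\PP(\mathcal G_t\cap\{Z_t\in\cdot\,\})$.

\medskip
{\bf - Third step:} One step of the induction.

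Suppose that $t,t+\tau\in\mathcal T$, and that $[t,t+\tau]$ lies in one affine piece, with slope $\widetilde\sigma$ and measure $\widetilde\mu$. In this step we write $s=s_t$ and $s'=s_{t+\tau}=s+\widetilde\sigma\tau$. Note that $s$ is much larger than $\tau$. We claim that
\begin{equation}\label{step}
\Sigma_{s'}(\rho_{t+\tau})\le e^{-(q-1)(D\widetilde\sigma-5\ep)\tau}\,\Sigma_s(\rho_t).
\end{equation}

Set aside one digit in every $M$ between the depths $t$ and $t+\tau$, by putting
\[\theta=\sum_{1\le i\le\tau/(M\ell)}e^{-iM\ell}\xi_{t/\ell+iM},\qquad g_\theta=a_\tau u(\theta).\]
Let $e^{-t-s}\widetilde y$ be the sum of the terms of $x$ of depth larger than $t+s$. Then
\[Z_t=u(\theta)Z',\qquad Z_{t+\tau}=g_\theta Z',\qquad Z'=u(e^{-s}\widetilde y)Z'',\]
where $\theta$, $\widetilde y$ and $(Z'',\mathcal G_t)$ are independent. Moreover $\widetilde y=cY+O(e^{-(1+\widetilde\sigma)\tau})$, with $Y$ of law $\widetilde\mu$ and $c$ as in Theorem~\ref{linear}.

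Let $\rho'=\PP(\mathcal G_t\cap\{Z'\in\cdot\,\})$. We have $\rho_t=\E\,u(\theta)\rho'$ and $\rho_{t+\tau}\le\E\,g_\theta\rho'$. Each possible value of $\theta$ has probability at least $e^{-\ep\tau}$. So (\ref{elem}), (\ref{move}) and convexity give
\begin{equation}\label{coins}
\Sigma_s(\rho')\le(Ce^{\ep\tau})^{q-1}\Sigma_s(\rho_t),\qquad\Sigma_{s'}(\rho_{t+\tau})\le\E\,\Sigma_{s'}(g_\theta\rho').
\end{equation}

Write $\rho'=\sum_Pw_P\rho_P$, where $P\in\mathcal P_{s-\tau}$ and $\rho_P$ is the law of $Z'$ given $\mathcal G_t\cap\{Z''\in P\}$. The preimage under $g_\theta$ of an atom of $\mathcal P_{s'}$ has diameter $O(e^{\tau-s})$, so it meets the supports of $O(1)$ measures $\rho_P$. By (\ref{elem}),
\begin{equation}\label{local}
\Sigma_{s'}(g_\theta\rho')\le C^{q-1}\sum_Pw_P^q\,\Sigma_{s'}(g_\theta\rho_P),\qquad\sum_Pw_P^q\,\Sigma_s(\rho_P)\le\Sigma_s(\rho').
\end{equation}

Fix $P$, condition on $\mathcal G_t\cap\{Z''\in P\}$, and let $z_P$ be a possible value of $Z''$. Since $Z''=u(O(1))a_tu(x_{t/\ell})z_0$, we have $\inj(z_P)\gg e^{-s/2}$ and $\inj(g_\theta z_P)\gg e^{-\tau-s/2}$. Write $Z''=\exp(e^{-s}V')z_P$ with $|V'|\ll e^\tau$, and let $V=V'+cY$. Then
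\[Z'=\exp\big(e^{-s}(V+R)\big)z_P,\qquad g_\theta Z'=\exp\big(e^{-s}\Ad(g_\theta)(V+R)\big)g_\theta z_P,\]
where $|R|\ll e^{-(1+\widetilde\sigma)\tau}+e^{\tau-s}\ll e^{-(1+\widetilde\sigma)\tau}$. Both exponential charts are uniformly bi-Lipschitz on the balls involved, whose radii are $O(e^{2\tau-s})$.

Hence the atom $\mathcal P_s(Z')$ and $\lfloor V\rfloor$ determine each other up to $O(1)$ choices. Given $\theta$, the same holds for $\mathcal P_{s'}(g_\theta Z')$ and $\lfloor e^{\widetilde\sigma\tau}\Ad(g_\theta)V\rfloor$. Completing $\theta$ into an infinite series, with new independent digits, multiplies $g_\theta$ on the left by a bounded element. Theorem~\ref{linear} therefore yields
\[H\big(\mathcal P_{s'}(g_\theta Z')\mid\theta\big)\ge H\big(\mathcal P_s(Z')\big)+(D\widetilde\sigma-2\ep)\tau.\]

The probability vectors $(p_i)$ which occur here have $e^{O(\tau)}$ non-zero entries. They thus satisfy $\sum_ip_i^q=1-(q-1)H(p)+O_\tau((q-1)^2)$. If $q$ is close enough to $1$, we get
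\[\E\,\Sigma_{s'}(g_\theta\rho_P)\le e^{-(q-1)(D\widetilde\sigma-3\ep)\tau}\,\Sigma_s(\rho_P).\]
Together with (\ref{coins}) and (\ref{local}), this proves (\ref{step}).

\medskip
{\bf - Last step:} Iteration.

Let $S=s_{j\ell}$ and $\rho=\PP(\mathcal G_{\max\mathcal T}\cap\{Z_{j\ell}\in\cdot\,\})$. At the first time $t\in\mathcal T$ we have $\Sigma_{s_t}(\rho_t)\le1$ and $s_t\le\ep T$. We apply (\ref{step}) successively. It is not available on at most two steps, nor between $\max\mathcal T$ and $j\ell$, and there we use (\ref{move}). This gives
\[\Sigma_S(\rho)\le e^{-(q-1)(DS-(D+6)\ep T)}.\]
So the atoms $P\in\mathcal P_S$ with $\rho(P)>e^{-DS+(D+7)\ep T}$ carry a total mass at most $e^{-(q-1)\ep T}$.

On the support of $\rho$ the injectivity radius is $\gg_\tau e^{-S/2}$, so every atom charged by $\rho$ satisfies $m(P)\gg e^{-DS}$. On each of the remaining atoms, $F$ exceeds its $m$-average by at most $2e^{-S}\Lip F$. Since $S$ is at least the number $s$ of the statement, summing over these atoms proves the proposition.
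\end{proof}

It remains to remove the factor $e^{\ep T}$. For $\tau=j\ell$, define
\[\Pi_\tau f(z)=\E f(a_\tau u(x_j)z).\]
Then $\Lip\Pi_\tau f\ll e^\tau\Lip f$, and
\begin{equation}\label{markov}
\nu_{k+j,T}(f)=\nu_{k,T}(\Pi_\tau f)\qquad\text{if }(k+j)\ell\le T.
\end{equation}
Part (i) of the next lemma is the usual final step of the method of \cite{BHZ1}. Part (ii) says that the walk damps high frequencies; compare \cite{DD}.

\begin{lemma}\label{smooth}
There is $\alpha\in(0,1]$ such that the following holds whenever $\|f\|_{(s)}\le1$.

\noindent{\rm(i)} $\|\Pi_\tau f-m(f)\|_{L^2(m)}\ll e^{s-\alpha\tau}$.

\noindent{\rm(ii)} If $s\ge4\tau$, $\tau$ is large and $\eta\in(0,1)$, there is a function $\widetilde f$ with $m(\widetilde f)=m(f)$,
\[\|\widetilde f\|_{(s-(1-\eta)\tau)}\ll1\qquad\text{and}\qquad\|\Pi_\tau f-\widetilde f\|_{L^2(m)}\ll e^{-\alpha\eta\tau}.\]
\end{lemma}

\begin{proof}
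Write $\theta=x_j$, $g_\theta=a_\tau u(\theta)$ and $\Phi=\Pi_\tau f$.

(i) Let $\theta'$ be an independent copy of $\theta$. Since $g_\theta g_{\theta'}^{-1}=u(e^\tau(\theta-\theta'))$, (\ref{mix}) gives
\[\|\Phi-m(f)\|_2^2\ll e^{2s}\big(\PP(|\theta-\theta'|\le e^{-\tau/2})+e^{-\alpha_2\tau/2}\big).\]
We conclude by Lemma~\ref{poly}.

(ii) Let $\Lambda=e^{\tau-s}$. Fix a smooth function $\chi$ on $\g$, equal to $1$ on the ball of radius $2$ and supported in the ball of radius $3$. For a given $z\in X$, put
\[G_\theta(v)=\chi(v)f(g_\theta\exp(\Lambda v)z)=\chi(v)f\big(\exp(\Lambda\Ad(g_\theta)v)\,g_\theta z\big),\qquad\overline G=\E G_\theta.\]
Let $(e_i)$ be an orthonormal basis of $\g_-$, and let $e_i(\theta)=\Ad(u(-\theta))e_i$. Since $\Ad(g_\theta)e_i(\theta)=e^{-\tau}e_i$, the derivatives of $G_\theta$ along the $e_i(\theta)$ are $O(1)$. With $K_\theta(\xi)=1+\sum_i\langle\xi,e_i(\theta)\rangle^2$, Plancherel's formula gives $\int K_\theta|\widehat{G_\theta}|^2\ll1$.

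By the Cauchy--Schwarz inequality, $|\E\widehat{G_\theta}|^2\le\E(K_\theta^{-1})\,\E(K_\theta|\widehat{G_\theta}|^2)$. Hence, for $|w|\le e^{-\eta\tau}$,
\begin{equation}\label{fourier}
\|\overline G(\cdot+w)-\overline G\|_2^2\ll\sup_{\xi\in\g}\ \min(1,|\xi||w|)^2\ \E K_\theta(\xi)^{-1}.
\end{equation}
If $|\xi|\le e^{\eta\tau/2}$, the first factor is at most $e^{-\eta\tau}$. Suppose that $|\xi|>e^{\eta\tau/2}$. By (\ref{bracket}), the vectors $e_i(x)$, $x\in\R^d$, span $\g$. So one of the quadratic polynomials $x\mapsto\langle\xi,e_i(x)\rangle$ has norm $\gg|\xi|$. Lemma~\ref{poly} with $r=e^{-\eta\tau/4}$ bounds the second factor by $O(e^{-\alpha_0\eta\tau/4}+e^{-\eta\tau/2})$. Thus (\ref{fourier}) is $O(e^{-2\alpha\eta\tau})$ for a suitable $\alpha$, and in particular
\[\int_{|v|\le1}\big|\Phi(\exp(\Lambda(v+w))z)-\Phi(\exp(\Lambda v)z)\big|^2dv\ll e^{-2\alpha\eta\tau}.\]

Replacing $\exp(\Lambda(v+w))$ by $\exp(\Lambda w)\exp(\Lambda v)$ changes the value of $\Phi$ by $O(e^{s+\tau}\Lambda^2)=O(e^{-\tau})$. We integrate in $z$ and use the invariance of $m$, to obtain
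\[\|\Phi(\exp(\Lambda w)\,\cdot\,)-\Phi\|_{L^2(m)}\ll e^{-\alpha\eta\tau}\qquad(|w|\le e^{-\eta\tau}).\]
It suffices to let $\widetilde f$ be the convolution of $\Phi$ with a smooth probability bump of radius comparable to $\Lambda e^{-\eta\tau}$ on $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T=n\ell$ be large, and let $\|f\|_{(\sigma T)}\le1$. Fix $\eta\in(0,1/10]$ such that
\[(D-\kappa')\sigma+4D\eta\le\kappa.\]
Let $\tau'$ be the largest multiple of $\ell$ below $\eta T$, and $\tau$ the largest one below $\alpha\tau'/8$. Put $s_i=\sigma T-i(1-\eta)\tau$, and let $I$ be the first index with $s_I<4\tau$. Then $s_I\ge0$ and $I$ is bounded independently of $T$. Since $\sigma\le1/2$, we have $I\tau\le5T/9$.

Starting from $f_0=f$, Lemma~\ref{smooth}(ii) provides $f_1,\dots,f_I$ with $m(f_i)=m(f)$ and $\|f_i\|_{(s_i)}\ll1$. Here and below, the constants may depend on $\sigma$. Set
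\[F_i=|\Pi_\tau f_i-f_{i+1}|,\ \ \tau_i=\tau\ \ (i<I),\qquad F_I=|\Pi_{\tau'}f_I-m(f)|,\ \ \tau_I=\tau',\]
and define $j_i$ by $j_i\ell=T-i\tau-\tau_i$. Then $j_i\ell\ge T/4$, and (\ref{markov}) gives
\[|\nu_n(f)-m(f)|\le\sum_{i=0}^I\nu_{j_i,T}(F_i).\]

The functions $F_i$ are uniformly bounded, and $\Lip F_i\ll e^{s_i+\tau_i}$. By Lemma~\ref{smooth}, $m(F_i)\ll e^{-\alpha\eta\tau}$ for $i<I$ and $m(F_I)\ll e^{-\alpha\tau'/2}$. Thus $m(F_i)\ll e^{-2\ep T}$ for some $\ep>0$ independent of $T$.

The pair $(j_i,s_i+2\tau_i)$ satisfies (\ref{admissible}). Indeed $\kappa+\kappa'\le2d\le D-\kappa'$, so that
\[(D-\kappa')(s_i+2\tau_i)+(\kappa+\kappa')(i\tau+\tau_i)\le(D-\kappa')(\sigma T+\eta i\tau+3\tau_i)\le\kappa T.\]
Proposition~\ref{flat} now yields $\nu_{j_i,T}(F_i)\ll e^{-\ep T}+e^{-\tau_i}+e^{-cT}$. Since $\tau_i\gg T$, the theorem follows.
\end{proof}

\section{Examples}\label{secex}

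In this section $\Gamma=\SL_{d+1}(\Z)$, $z_0=\Z^{d+1}$, and $\mu$ is the multinomial measure associated with $\pi$. Thus $T=n\log b$, and $x_n=\mathbf k/b^n$ for a random integer vector $\mathbf k$. By Hoeffding's inequality, $\sum_n\PP(\mathbf k\notin\mathcal A_n)<\infty$.

\subsection{Congruence lattices: Proof of Theorem~\ref{ubiq}}

Take $\mu'=\delta_0$. Since $a_Tu(\mathbf k/b^n)\Z^{d+1}=L_{n,\mathbf k}$, the measure $\nu_n$ is the law of $L_{n,\mathbf k}$, and $\lambda_n=e^{-\sigma^*T}$.

$\bullet$ Let $\delta<1$, and put $f_n(z)=\min\big(1,\lambda_n^{-\delta}\min_{\mathbf k\in\mathcal A_n}\dist(z,L_{n,\mathbf k})\big)$. By Theorem~\ref{main},
\[m\{f_n=1\}\le m(f_n)\le\PP(\mathbf k\notin\mathcal A_n)+Ce^{-cT}.\]
The Borel--Cantelli lemma gives the first assertion.

$\bullet$ Let $\delta\ge1$. If $\gamma>D/\delta$, then $\sum_n\#\mathcal A_n\,\lambda_n^{\delta\gamma}<\infty$, so $\dim S_\pi(\delta)\le D/\delta$.

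For the lower bound we use the mass transference principle \cite{BV}. It states that if $r_i\to0$, $0<\gamma<D$, and $\limsup B(z_i,r_i^{\gamma/D})$ has full Lebesgue measure in a ball of $\R^D$, then $\dim\limsup B(z_i,r_i)\ge\gamma$. Let $\gamma<D/\delta$. The first assertion, applied with an exponent in $(\delta\gamma/D,1)$, verifies this hypothesis in a bi-Lipschitz chart of $X$, for radii equal to any fixed multiple of $\lambda_n^\delta$. Hence $\dim S_\pi(\delta)\ge\gamma$.\qed

\subsection{Farey arcs: Proof of Theorem~\ref{farey}}

Take $d=1$, and let $\mu'$ be the Lebesgue measure on $[0,1]$. Then $e^T=Q^2$ and $\sigma^*=\kappa/2$, and $\nu_n$ is the law of $Z=a_Tu(x)\Z^2$.

For $u,v\le1<u+v$ and $0<w<1/(uv)$, let $L(u,v,w)$ be the lattice spanned by $(wu,u)$ and $(wv-1/u,v)$. By \cite{AC}, the map $L$ is injective, it sends the interior $\mathcal O$ of its domain diffeomorphically onto an open set of full measure, and $m$ becomes $du\,dv\,dw/\zeta(2)$. The marginal law of $(u,v)$ is therefore $\omega$. The vectors $(Q(qx-p),q/Q)$ and $(Q(q'x-p'),q'/Q)$ form a basis of $Z$, so
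\[Z=L\big(q/Q,\ q'/Q,\ Q^2(x-p/q)\big).\]

$\bullet$ Let $0<\sigma<\sigma'<\kappa$. By Theorem~\ref{main} and (\ref{coupling}), we can couple $Z$ with a lattice $Z'$ of law $m$ so that $\dist(Z,Z')\le Q^{-\sigma'}$ with probability tending to $1$. Choose a compact subset of $L(\mathcal O)$ of measure close to $1$. The map $L^{-1}$ is Lipschitz near it. When $Z'$ belongs to it, the coordinates $(u,v)$ of $Z$ and $Z'$ thus differ by $O(Q^{-\sigma'})$. They then lie in the same square, unless those of $Z'$ are within $O(Q^{-\sigma'})$ of the grid. This last event has probability $o(1)$. Hence the sum in Theorem~\ref{farey} tends to $0$.

$\bullet$ Let $\sigma>\kappa$. Farey arcs of order $Q$ have length at least $Q^{-2}=b^{-n}$, so a $b$-adic interval of generation $n$ meets at most two open arcs. With probability tending to $1$, the pair $(q,q')$ therefore belongs to a set of $Q^{2\kappa+o(1)}$ elements. The corresponding squares have a total area $o(1)$, and the sum tends to $2$.\qed

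\end{document}
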